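# Solving a linear system is as hard as multiplying matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that exactly solving one $n\times n$ linear system in characteristic zero takes $\Omega(n^\omega)$ arithmetic operations, where $\omega$ is the exponent of matrix multiplication. This is the converse of Strassen's 1969 reduction. The bound holds for one coordinate of the solution, for random inputs, for positive definite matrices, and for algorithms that branch and extract roots. Solving $t$ systems takes $\Omega(tn^\omega)$ operations.

Over large prime fields, the same argument proves that the one-way function and key agreement of Couteau, Melissaris and Sajith are secure against algebraic adversaries up to cost $\Omega(n^\omega)$. For unrestricted adversaries we give a worst-case to average-case reduction with nearly quadratic amortized overhead. It bases fine-grained public-key encryption on the worst-case hardness of computing the ranks of polynomially many matrices.

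## 1. Introduction

### 1.1 Previous results

A linear system $Mx=y$ can be solved with $n^{\omega+o(1)}$ operations [Str, BH]. Conversely, matrix inversion, the determinant [BS] and several related problems [BKL] are as hard as matrix multiplication; see [BCS, Ch. 16]. Solving a single system has been missing from this list. As Bafna and Vyas put it, "there is no known reduction in the other direction" [BV]. Whether $n^{2+\varepsilon}$ operations suffice is a well-known question in numerical analysis [Tre]. Strong lower bounds are known in restricted models, such as matrix–vector queries [DEM].

The closest result is due to Andrews [And], building on Andrews and Forbes [AF]. In characteristic zero, every nonzero polynomial in the ideal of $r\times r$ minors needs $\Omega(r^\omega)$ multiplications. He used this for polynomial identity testing.

Couteau, Melissaris and Sajith [CMS] propose to base fine-grained cryptography on linear systems. They study two constructions:

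* the function $f(M,x)=(M,Mx)$;
* a key agreement with transcript $\tau=(M,a^\top M,Mb)$ and key $K=a^\top Mb$.

Here $M,x,a,b$ are uniform over $\mathbb F_q$, and the honest parties use $O(n^2)$ operations. The second construction is also a public-key encryption scheme, with public key $(M,a^\top M)$ and ciphertext $(Mb,K+\text{message})$. The *advantage* of an adversary is its advantage in distinguishing $(\tau,K)$ from $(\tau,u)$, where $u\in\mathbb F_q$ is uniform and independent.

They prove one-wayness assuming that a $2^{-n^c}$ fraction of matrices is hard, for some $c<0.32$. They prove infinitely-often security of a one-bit version of the key agreement from an average-case assumption on rank. Their main open problem is an unconditional fine-grained worst-case to average-case reduction for linear systems. Such a reduction was known only under a cryptographic assumption [VZ]. Related constructions of fine-grained public-key encryption use average-case assumptions [LLW] or bound the adversary's depth [DVV].

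### 1.2 The algebraic model

A *tree* over a field $F$ is a finite computation tree with the following operations.

* Affine combinations of inputs and earlier values, with arbitrary constants from $F$, are free.
* A product, a reciprocal or a zero test costs one.
* Over $\mathbb R$, an *extended tree* may also test signs and take real $r$-th roots, at cost one each.

An undefined operation returns $0$. A leaf outputs computed values or a bit. A *randomized tree* is a distribution over trees. This is a nonuniform version of the field-operation model of [CMS], with comparisons read as equality tests.

The exponent $\omega$ depends only on the characteristic of $F$ [BCS, (15.18)]. For $n\ge3$ put
$$\Lambda(n)=\tfrac16\lfloor n/3\rfloor^{\omega}.$$

### 1.3 New results

**Theorem 1.** Consider the task of computing the last coordinate of each of $M_1^{-1}y_1,\dots,M_t^{-1}y_t$, where the $M_i$ are $n\times n$.

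(a) In characteristic zero, a tree that succeeds at cost at most $s$ on a Zariski-dense set of inputs has $s\ge t\Lambda(n)$.

(b) Over $\mathbb R$, draw the input from any distribution with a density. A randomized extended tree that succeeds at cost at most $s$ with positive probability has $s\ge t\Lambda(n)$.

Both statements also hold when the $M_i$ range over symmetric matrices. They also hold for computing the full solution of one banded system of order $tn$, with entries in the positions $|i-j|<n$.

Thus the worst-case and average-case exponents of linear system solving both equal $\omega$. Part (b) covers Gaussian systems, and it covers positive definite systems of condition number at most $1.01$. The model includes the square roots used by Cholesky and QR methods.

The *degree* of a tree is the largest degree of a reduced numerator or denominator that arises when it is run on indeterminates. A tree of cost at most $T$ on every path has degree at most $2^T$ (Lemma 9).

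**Theorem 2.** Let $\mathbb F_q$ have characteristic $p>3$. Consider a randomized tree of cost at most $T<\Lambda(n)$ on every path and of degree at most $\Delta<p$.

(a) It inverts $f$ with probability at most $((T+1)\Delta+2n)/q$.

(b) Its advantage against the key agreement is at most $3T\Delta/q$.

Since $\omega\le9/4$ over every field (OpenAI over $\mathbb C$; [ABZ] in general), the degree hypothesis is automatic when $\log_2p\ge n^{9/4}$. Both bounds are then at most $p^{-1/2}$ for large $n$. The exponent in Theorem 2 is optimal, because solving the system breaks both constructions.

The next theorem applies to arbitrary algorithms, including those that use the bits of field elements.

**Theorem 3.** Fix a prime $p$ and constants $\gamma>0$ and $\beta>2+\frac1{4+4\gamma}$. Let $t=\lceil n^\gamma\rceil$, and let $q$ be a power of $p$ with $\log q=n^{o(1)}$.

(a) Suppose a time-$T$ algorithm solves a uniformly random invertible $n\times n$ system over $\mathbb F_q$ with probability at least $\alpha$. Then *any* $t$ systems of this size, of any ranks, can be solved or declared inconsistent in total time $t\cdot\widetilde O((T+n^\beta)/\alpha)$.

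(b) Suppose a time-$T$ algorithm has advantage at least $\varepsilon\ge16/q$ against the key agreement. Then the ranks of *any* $t$ matrices of size $n\times n$ can be computed in total time $t\cdot\widetilde O((T+n^\beta)/\varepsilon^2)$.

The reductions are uniform and black-box, given $\alpha$ or $\varepsilon$. All $t$ answers are simultaneously correct with probability at least $2/3$.

Taking $\gamma$ large brings $\beta$ arbitrarily close to $2$. So Theorem 3 solves the open problem of [CMS] in amortized form. Theorems 1 and 2 give the single-instance equivalence in the algebraic model.

**Superquadratic bounds.** The preprint [Thin] reports that the dual exponent of matrix multiplication equals $1/2$, with the upper bound derived by Vassilevska Williams from a lower-bound argument of OpenAI. This implies $\omega>2$. I have not checked that argument, and no proof below uses it. Granting it, Theorem 1 shows that real linear systems *cannot* be solved exactly in $n^{2+o(1)}$ operations. It also makes the polynomial security gap in Theorem 2 unconditional over sufficiently large prime fields (Remark 10).

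**What is not proved.** The lower bounds concern exact solutions, and they do not cover small positive characteristic. A single-instance reduction for unrestricted algorithms remains open.

### 1.4 The idea

Baur and Strassen extract matrix multiplication from the determinant by differentiation. This fails for linear systems, because the gradient of $a^\top M^{-1}y$ with respect to $M$ has rank one. We look instead at the quantities by which the algorithm *divides*.

Write $M=LDU$ and send the pivots to infinity at separated rates $d_1\gg\dots\gg d_n$. For every $j$, we show that the algorithm divides by, or takes a root of, a quantity whose leading monomial involves $d_j$. A linear combination of the logarithms of these quantities then behaves like $\sum_j\mu_j\log d_j$, with all $\mu_j\neq0$. Its third derivative contains the matrix multiplication tensor.

Andrews's theorem suggested this approach. Indeed, for one general matrix, Theorem 1(a) can be deduced from it up to a constant factor: carry numerators and denominators separately, and note that the final denominator is a nonzero multiple of $\det M$. I have not seen this consequence recorded. The proof below is direct, and it also handles roots, symmetric matrices, many systems and large positive characteristic. Degenerating to products of leading principal minors is an idea of [AF, And].

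## 2. The pole theorem

Let $k$ be a field. Let $M_1,\dots,M_t$ be $n\times n$ matrices of independent indeterminates, either all general or all symmetric. Put $M=\operatorname{diag}(M_1,\dots,M_t)$.

A *program* is a finite sequence of *values* in an extension field of $k(M)$. Each value is either a $k$-affine combination of entries of $M$ and earlier values, or the result of a *nonlinear step*. A nonlinear step is one of:

* a product of two earlier values;
* the reciprocal of a nonzero earlier value;
* an $r$-th root of a nonzero earlier value.

The operand of a reciprocal or root step is called *critical*. A program is *admissible* in either of two cases:

1. $k$ has characteristic zero.
2. $k$ has characteristic $p>3$, there are no root steps, and every critical value has a numerator of degree less than $p$.

A rational function *has a pole along* $\det M_i$ if $\det M_i$ divides its reduced denominator.

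**Theorem 4.** Suppose an admissible program with $s$ nonlinear steps computes, for each $i$, a rational function with a pole along $\det M_i$. Let $m=\lfloor n/3\rfloor$. Then the direct sum of $t$ copies of the $m\times m$ matrix multiplication tensor has border rank at most $6s$. In particular, $s\ge t\Lambda(n)$.

Border rank is taken over an algebraically closed field of the same characteristic. We use two standard facts.

* A tensor has border rank at most $R$ exactly when it satisfies all polynomial identities satisfied by a generic sum of $R$ rank-one tensors [BCS, Ch. 20]. These identities are generated by identities over the prime field.
* If the direct sum in Theorem 4 has border rank at most $R$, then $tm^\omega\le R$. This is Schönhage's asymptotic sum inequality [Sch].

## 3. Proof of the pole theorem

### 3.1 Expanding in the pivots

Let $N=tn$. Factor $M=LDU$, where $D=\operatorname{diag}(d_1,\dots,d_N)$ and $L,U$ are block diagonal and unit lower and upper triangular, respectively. The $d_j$ and the off-diagonal entries in the triangular blocks of $L,U$ are algebraically independent generators of $k(M)$. We call them the *coordinates*. In the symmetric case $U=L^\top$, and only $L$ and $D$ supply coordinates.

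Let $\kappa$ be a separable closure of $k(L,U)$. Put $\Gamma=\mathbb Q$ in characteristic zero and $\Gamma=\frac12\mathbb Z$ otherwise. Order $\Gamma^N$ lexicographically. Let $H$ be the field of Hahn series
$$h=\sum_{\gamma\in\Gamma^N}c_\gamma d^\gamma,\qquad c_\gamma\in\kappa,$$
in which every nonempty subset of the support has a largest element.

For $h\ne0$, write $\lambda(h)=(\lambda_1(h),\dots,\lambda_N(h))$ for the largest exponent in its support. Then $\lambda(gh)=\lambda(g)+\lambda(h)$. The series with no positive exponent form a ring $\mathcal O$. Those with only negative exponents form its maximal ideal $\mathfrak m$, and $\mathcal O/\mathfrak m=\kappa$.

We use Neumann's lemma [Neu]: if a Hahn series $\rho$ has only negative exponents, then every power series in $\rho$ defines a Hahn series, and each of its coefficients is a finite sum. In characteristic zero, the binomial series therefore shows that $z^r-h$ splits over $H$ for every $h\in H$. The inclusion $k(M)\subset H$ thus extends, one root at a time, to the field generated by the program. From now on all values lie in $H$.

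**Lemma 5.** The program has the following property.

> $(*)$ For each block, with last index $e$, some value contains a term with a negative power of $d_e$.

*Proof.* Let $g=P/Q$ be in lowest terms with $\det M_i\mid Q$, and let $e$ be the last index of block $i$. The series with no negative power of $d_e$ form a ring, on which setting $d_e=0$ is a homomorphism. This homomorphism kills $Q$, since $\det M_i$ is the product of the pivots of block $i$.

If $g$ were in that ring, the homomorphism would also kill $P=gQ$. The matrices $LDU$ with $d_e=0$ are dense in the irreducible hypersurface $\det M_i=0$. So $\det M_i$ would divide $P$, a contradiction. ∎

The rest of the proof uses only admissibility and $(*)$.

### 3.2 Every pivot is seen by a critical value

**Lemma 6.** Write a generic square matrix as
$$Z=d\,\ell u^\top+\operatorname{diag}(0,Z'),\qquad \ell_1=u_1=1.$$
Over any field, a nonconstant polynomial $P(Z)$ has positive degree in $d$ when expressed in the variables $d,\ell,u,Z'$. The same holds for symmetric matrices, with $u=\ell$.

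*Proof.* We may assume that the field is algebraically closed. Suppose the expression does not involve $d$. Then
$$P(R+\operatorname{diag}(0,Z'))=P(\operatorname{diag}(0,Z'))\tag{1}$$
for all $R=d\ell u^\top$. By density, (1) holds for all $R$ of rank at most one.

Take $R$ supported in the lower right block. We see that $P(\operatorname{diag}(0,Z'))$ is unchanged when a rank-one matrix is added to $Z'$. Every matrix is a sum of rank-one matrices, so this polynomial is constant. By (1), $P$ is constant. The same argument works with symmetric rank-one matrices. ∎

**Lemma 7.** For every $j\in[N]$, some critical value $g$ has $\lambda_j(g)\neq0$ as an element of $k$.

*Proof.* Let $e$ be the last index of the block containing $j$, and let $J=\{j,\dots,e\}$. Define:

* $Z=L_{JJ}D_{JJ}U_{JJ}$, the Schur complement that remains in this block before pivot $j$;
* $\kappa_j\subseteq\kappa$, the separable closure of the field generated over $k$ by the coordinates of $L,U$ outside $L_{JJ},U_{JJ}$;
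* $\mathbb K$, the field of Hahn series in $d_{e+1},\dots,d_N$ with coefficients in $\kappa_j$.

The coordinates in $L_{JJ},D_{JJ},U_{JJ}$ are algebraically independent over $\mathbb K$, as one sees by comparing coefficients of monomials in $d$. So $Z$ is a generic matrix over $\mathbb K$, or a generic symmetric matrix in the symmetric case.

Because the order is lexicographic, every $h\in H$ is a Hahn series in $d_{<j}=(d_1,\dots,d_{j-1})$:
$$h=\sum_{\gamma\in\Gamma^{j-1}}h_\gamma\,d_{<j}^{\gamma},\tag{2}$$
whose coefficients $h_\gamma$ are Hahn series in $d_j,\dots,d_N$. Consider the $k$-algebra
$$\mathcal R=\{h\in H:\ h_\gamma\in\mathbb K[Z]\text{ for all }\gamma\}.$$

Every input $M_{uv}=\sum_iL_{ui}d_iU_{iv}$ lies in $\mathcal R$. Indeed, the terms with $i<j$ have coefficients in $\kappa_j$, the terms with $i\in J$ sum to zero or to an entry of $Z$, and the terms with $i>e$ lie in $\mathbb K$.

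No element of $\mathcal R$ contains a negative power of $d_e$. By $(*)$, some value lies outside $\mathcal R$. The first such value must be a reciprocal or a root of a critical value $g\in\mathcal R$. Let $P\in\mathbb K[Z]$ be the leading coefficient of $g$ in the expansion (2).

We claim that $P$ is nonconstant. Otherwise $g=P\,d_{<j}^{\gamma}(1+\rho)$, where $P\in\mathbb K^*$ and $\rho\in\mathcal R$ has only negative exponents in (2). By Neumann's lemma, the geometric series gives $1/g\in\mathcal R$. In characteristic zero, $\mathbb K$ contains all $r$-th roots of $P$, so the binomial series puts all $r$-th roots of $g$ in $\mathcal R$ as well. This contradicts the choice of $g$.

By Lemma 6, $P$ has positive degree in $d_j$. That degree is $\lambda_j(g)$, which proves the lemma in characteristic zero.

In characteristic $p$, write $g=G_1/G_2$ with $G_1,G_2\in k[M]$ and $\deg G_1<p$. The entries of $M$ are linear in the pivots. Hence
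$$1\le\lambda_j(g)=\lambda_j(G_1)-\lambda_j(G_2)\le\deg G_1<p.\qquad∎$$

Since $\kappa$ is infinite, Lemma 7 lets us choose constants $c_g\in\kappa$, one for each critical value, such that
$$\mu_j:=\sum_{g\text{ critical}}c_g\lambda_j(g)\neq0\qquad\text{for all }j\in[N].\tag{3}$$

### 3.3 A third-order perturbation

In each block choose three consecutive intervals $I_1<I_2<I_3$ of $m$ indices each. Let $X$ be the block diagonal $N\times N$ matrix that has, within each block, new variables

* $A_{uv}$ at the positions $(u,v)\in I_1\times I_2$;
* $B_{vj}$ at the positions $(v,j)\in I_2\times I_3$;
* $C_{ju}$ at the positions $(j,u)\in I_3\times I_1$.

All other entries are zero. In the symmetric case, add the transpose.

We work in the truncated polynomial ring $\mathcal B=H[A,B,C]/(A,B,C)^4$. Since $6$ is invertible, logarithms and binomial powers of elements with constant term $1$ are defined in $\mathcal B$ and satisfy their usual identities.

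Factor $I+X=L_X\Pi U_X$, where $\Pi=\operatorname{diag}(\pi_1,\dots,\pi_N)$ and $L_X,U_X$ are unit triangular. All three factors have coefficients in $k$ and constant term $I$. Put
$$L'=L\,D^{1/2}L_XD^{-1/2},\qquad D'=D\Pi,\qquad U'=D^{-1/2}U_XD^{1/2}\,U.$$
In the symmetric case $U'=L'^\top$. In both cases,
$$L'D'U'=M+LD^{1/2}XD^{1/2}U,\tag{4}$$
which is affine in $A,B,C$.

For $u>v$, the $(u,v)$ entry of $D^{1/2}L_XD^{-1/2}$ carries the factor $(d_u/d_v)^{1/2}\in\mathfrak m$. So all coefficients of $L'-L$ lie in $\mathfrak m$. The same holds for $U'-U$.

The partial derivatives with respect to the coordinates extend to commuting derivations of $H$. Those for $L,U$ act on the coefficients in $\kappa$, and those for the $d_j$ act on the monomials. Let $\delta$ be the vector of changes in the coordinates from $(L,D,U)$ to $(L',D',U')$. Its entries have zero constant term. By the Leibniz rule, Taylor's formula
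$$\sigma(h)=\sum_{|\nu|\le3}\frac{\partial^\nu h}{\nu!}\,\delta^\nu$$
defines a $k$-algebra homomorphism $\sigma:H\to\mathcal B$. It sends $M$ to the matrix (4).

We claim that for every $h\ne0$, the polynomial $\sigma(h)/h$ has coefficients in $\mathcal O$ and
$$\sigma(h)/h\equiv\prod_j\pi_j^{\lambda_j(h)}\pmod{\mathfrak m}.\tag{5}$$

To see this, note that the change in $d_j$ is $d_j(\pi_j-1)$. Neither the operators $d_j^r\partial_{d_j}^r$ nor the derivations for $L,U$ enlarge the support of a series. Hence every term of $\sigma(h)/h$ has coefficients in $\mathcal O$.

A term involving a derivative for $L$ or $U$ contains an entry of $L'-L$ or $U'-U$, so it vanishes modulo $\mathfrak m$. For the remaining terms,
$$\frac{d^\nu\partial_d^\nu h}{\nu!\,h}\equiv\prod_j\binom{\lambda_j(h)}{\nu_j}\pmod{\mathfrak m}.$$
Multiplying by $\prod_j(\pi_j-1)^{\nu_j}$ and summing over $\nu$ gives (5).

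Now define
$$\Phi=\sum_{g\text{ critical}}c_g\log\frac{\sigma(g)}g.$$
By (3) and (5), $\Phi$ has coefficients in $\mathcal O$, and
$$\Phi\equiv\sum_j\mu_j\log\pi_j\pmod{\mathfrak m}.\tag{6}$$

### 3.4 The trilinear part has small rank

For $\varphi\in\mathcal B$, write $\varphi_0$ for its constant term. Write $\varphi_A$, $\varphi_{AB}$ and $\varphi_{ABC}$ for its parts of multidegree $(1,0,0)$, $(1,1,0)$ and $(1,1,1)$ in $(A,B,C)$, and similarly for the other multilinear parts.

**Lemma 8.** The trilinear form $\Phi_{ABC}$ has tensor rank at most $6s$ over $H$.

*Proof.* Let $V_{AB}$ be the $H$-span of the following rank-one bilinear forms:

* $\sigma(g)_A\sigma(h)_B$ and $\sigma(h)_A\sigma(g)_B$, for each product step $gh$;
* $\sigma(g)_A\sigma(g)_B$, for each critical value $g$.

There are at most $2s$ of them. Define $V_{BC}$ and $V_{CA}$ in the same way. Let $W$ be the span of all products of an element of one of these three spaces with a linear form in the remaining group of variables. Every element of $W$ has rank at most $6s$.

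Call $\varphi$ *good* if $\varphi_{AB}\in V_{AB}$, $\varphi_{BC}\in V_{BC}$, $\varphi_{CA}\in V_{CA}$ and $\varphi_{ABC}\in W$. The good elements form an $H$-vector space containing all affine polynomials. We show by induction that $\sigma$ sends every value to a good element. For the inputs this follows from (4), and affine combinations preserve it.

For a product step, put $\varphi=\sigma(g)$ and $\psi=\sigma(h)$. Then
$$(\varphi\psi)_{AB}=\varphi_0\psi_{AB}+\psi_0\varphi_{AB}+\varphi_A\psi_B+\psi_A\varphi_B\in V_{AB},$$
and likewise for the other two pairs. The part $(\varphi\psi)_{ABC}$ is $\varphi_0\psi_{ABC}+\psi_0\varphi_{ABC}$ plus six terms such as $\varphi_{AB}\psi_C$. All of these lie in $W$.

For a critical value $g$, put $\varphi=\sigma(g)/g-1$. It is good and has zero constant term. We have $(\varphi^2)_{AB}=2\varphi_A\varphi_B\in V_{AB}$, so the same calculation shows that $\varphi^2$ is good. The cube $\varphi^3$ has no bilinear part, and its trilinear part is $6\varphi_A\varphi_B\varphi_C\in W$. Since $\varphi^4=0$, every power series in $\varphi$ is good.

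This covers $\sigma(1/g)=g^{-1}(1+\varphi)^{-1}$. If $h^r=g$, it also covers $\sigma(h)=h(1+\varphi)^{1/r}$; this equality holds because an $r$-th root with constant term $1$ is unique. The induction is complete.

Finally, each $\log(\sigma(g)/g)=\log(1+\varphi)$ is good. Hence $\Phi$ is good. ∎

### 3.5 Identifying the limit

Let $X_{[j]}$ be the leading $j\times j$ submatrix of $X$. In $\mathcal B$,
$$\log(\pi_1\cdots\pi_j)=\log\det(I+X_{[j]})=\operatorname{tr}X_{[j]}-\tfrac12\operatorname{tr}X_{[j]}^2+\tfrac13\operatorname{tr}X_{[j]}^3.$$
The trilinear part is a sum over the triangles in $I_1\times I_2\times I_3$ whose largest index is at most $j$. Subtracting the formula for $j-1$ leaves the triangles whose largest index is exactly $j$. So (6) gives
$$\Phi_{ABC}\equiv\sum_{\text{blocks}}\ \sum_{u\in I_1,\,v\in I_2,\,j\in I_3}\mu_j\,A_{uv}B_{vj}C_{ju}\pmod{\mathfrak m},\tag{7}$$
with an extra factor $2$ in the symmetric case. All $\mu_j$ are nonzero. After rescaling the variables $C_{ju}$, the right side is the direct sum of $t$ copies of the $m\times m$ matrix multiplication tensor.

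By Lemma 8, $\Phi_{ABC}$ satisfies all polynomial identities over the prime field for tensors of rank at most $6s$. The homomorphism $\mathcal O\to\kappa$ preserves these identities. Hence the right side of (7) has border rank at most $6s$. Schönhage's inequality gives $tm^\omega\le6s$, which proves Theorem 4. ∎

## 4. From programs to trees

Run a tree on indeterminate inputs, answering each zero test in the field of rational functions. This determines its *generic path*. The values on this path form a program, once reciprocals of zero are replaced by the constant zero. A *guard* is a nonzero function that is tested or inverted on this path.

**Lemma 9.** Suppose no guard has a reduced numerator that vanishes at the input $z$. Then $z$ follows the generic path, and each computed value is the value at $z$ of the corresponding rational function. Moreover, if the generic path has cost at most $T$, the tree has degree at most $2^T$.

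*Proof.* By induction along the path, every function is regular at $z$ and every guard is nonzero at $z$. This proves the first statement.

For the second, keep all values over a common denominator. Initially all degrees are at most one. Affine combinations do not increase the degree bound, and a product or a reciprocal at most doubles it. ∎

**Proof of Theorem 1.** Take $k=F(y_1,\dots,y_t)$. By Cramer's rule, the last coordinate of $M_i^{-1}y_i$ is a nonzero polynomial of degree $n-1$ in $M_i$, divided by the irreducible polynomial $\det M_i$. It therefore has a pole along $\det M_i$, in both the general and the symmetric case.

(a) By Lemma 9, a Zariski-dense set of the successful inputs follows the generic path and computes the values of its rational functions. That path thus has cost at most $s$ and outputs the correct rational functions. Apply Theorem 4.

(b) By Fubini's theorem, some deterministic extended tree succeeds at cost at most $s$ on a set of positive Lebesgue measure. Partition this set according to the path taken and the signs of all operands on it. There are finitely many parts and each is semialgebraic, so one contains an open ball.

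On this ball each operand is either identically zero or nowhere zero, so every value is an analytic function. Replace undefined operations and roots of zero by the constant zero. Analytic functions on a ball form an integral domain. In its fraction field we obtain a program with at most $s$ nonlinear steps that computes the required rational functions. Apply Theorem 4.

For a banded system, write the matrix as $M+E$, where $M$ consists of the $t$ full diagonal blocks of order $n$. Adjoin the entries of $E$ and $y$ to the ground field. The arguments above give a program for
$$(M+E)^{-1}y=\sum_{r\ge0}(-M^{-1}E)^rM^{-1}y.$$
Since $M^{-1}=U^{-1}D^{-1}L^{-1}$, the $r$-th term is homogeneous of degree $r+1$ in $d_1^{-1},\dots,d_N^{-1}$. So the expansion is valid in $H$, and different terms cannot cancel. If $e$ is the last index of a block, coordinate $e$ of the term $r=0$ is $(L^{-1}y)_e/d_e\neq0$. Thus $(*)$ holds, and Sections 3.2–3.5 apply. ∎

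**Proof of Theorem 2.** By averaging, it suffices to treat a deterministic tree. It has at most $T$ guards. We use the Schwartz–Zippel lemma: a nonzero polynomial of degree $d$ vanishes at a uniform point with probability at most $d/q$.

(a) The matrix $M$ is singular with probability at most $n/q$. For invertible $M$, the vector $y=Mx$ is uniform. It therefore suffices to bound the probability, for uniform $(M,y)$, that $M$ is invertible and the tree outputs $(M^{-1}y)_n$.

Some guard numerator vanishes with probability at most $T\Delta/q$. Otherwise the output is the value of a fixed rational function $P/Q$. The program on the generic path is admissible over $\mathbb F_q(y)$, so Theorem 4 shows that $P/Q\ne(M^{-1}y)_n$.

After clearing denominators, agreement at a point forces a nonzero polynomial of degree at most $\Delta+n$ to vanish. This has probability at most $(\Delta+n)/q$. Adding the three bounds proves (a).

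(b) Regard the input as an $(n+1)\times(n+1)$ matrix $Y$. The two distributions are those of
$$G_1=\begin{pmatrix}M&Mb\\a^\top M&a^\top Mb\end{pmatrix},\qquad G_0=\begin{pmatrix}M&Mb\\a^\top M&u\end{pmatrix}.$$
On the generic path, replace each test of a guard by a step that computes its reciprocal. This gives an admissible program with at most $T<\Lambda(n+1)$ nonlinear steps. By Theorem 4, none of its values has a pole along $\det Y$. Hence $\det Y$ does not divide the reduced numerator $P$ of any guard.

Over the algebraic closure, the image of $G_1$ contains every singular matrix whose leading $n\times n$ block is invertible. These matrices are dense in the hypersurface $\det Y=0$. So $P\circ G_1$ is a nonzero polynomial of degree at most $3\Delta$. The same holds for $P\circ G_0$, which specializes to $P\circ G_1$ at $u=a^\top Mb$.

Under either distribution, the tree therefore reaches the leaf of the generic path except with probability at most $3T\Delta/q$. This bounds its advantage. ∎

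**Remark 10.** For each $n$ and all sufficiently large $p$, Theorem 2 holds with the characteristic-zero value of $\omega$. Indeed, a border rank lower bound over $\mathbb C$ is witnessed by an integer polynomial identity that takes a nonzero integer value on the matrix multiplication tensor. The witness remains valid modulo every prime that does not divide this value. Now use the border rank conclusion of Theorem 4.

## 5. Unrestricted algorithms

For a fixed invertible $M$ and a uniform $R$, the matrix $RM$ is uniform. The obstacle identified in [CMS] is the cost of this product. We avoid it by using the *same* $R$ for a whole batch. The queries become correlated, but each one has the right distribution, and a union bound needs nothing more.

Over every field and for every $c\ge1$, an $n\times n$ matrix can be multiplied by an $n\times\lceil n^c\rceil$ matrix with $n^{1+c+1/(4c)+o(1)}$ operations ([Uzn] in characteristic zero; [ABZ, Theorem 1.2] in general). Taking $c=1+\gamma$, we can compute
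$$R\,[M_1\mid\dots\mid M_t]$$
in time $O(tn^\beta)$. The slack in $\beta$ absorbs the cost of field arithmetic. By transposition, the same bound holds for multiplying all the $M_i$ by one matrix on the right.

**Proof of Theorem 3.** We use two standard facts. A uniform $c\times r$ matrix with $c\le r$ has rank $c$ with probability greater than $1/4$. A uniform square matrix is singular with probability at most $2/q$.

Below, "with high probability" means with error at most $n^{-C}$, for a constant $C$ as large as needed. This allows union bounds over all $t$ instances and all subroutine calls.

*Step 1: solving invertible systems.* Assume the hypothesis of (a). In one round, draw a uniform matrix $R$ and uniform vectors $z_i$. For each $i$, query the solver on
$$\bigl(RM_i,\ R(y_i+M_iz_i)\bigr),$$
subtract $z_i$ from the answer, and check the result against $M_ix=y_i$.

Suppose $M_i$ is invertible. Conditioned on $R$ being invertible, the query is a uniform invertible system, with solution $M_i^{-1}y_i+z_i$. Each round thus solves system $i$ with probability at least $\alpha/4$. A round takes time $O(t(T+n^\beta))$. After $O(\alpha^{-1}\log n)$ independent rounds, all invertible systems in the batch are solved with high probability.

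*Step 2: testing invertibility with a solver.* Given matrices $W_1,\dots,W_t$, draw uniform vectors $b_i$ and run Step 1 on the systems $(W_i,W_ib_i)$. Check whether it returns $b_i$.

For invertible $W_i$, the check passes with high probability. For singular $W_i$, the vector $b_i$ is uniform in a coset of $\ker W_i$ given the input to Step 1, so the check passes with probability at most $1/2$. Repeating $O(\log n)$ times tests the whole batch for invertibility.

*Step 3: testing invertibility with a distinguisher.* Assume instead the hypothesis of (b). In one round, draw a uniform $R$ and compute all the products $RW_i$. For each $i$, put $M=RW_i$, and draw a uniform row vector $r$, column vector $b$ and scalar $u$. Run the distinguisher on
$$(M,r,Mb,rb)\quad\text{and}\quad(M,r,Mb,u).$$
Let $\theta_i$ be the difference between the two acceptance probabilities.

If $W_i$ is invertible, then $M$ is uniform. Conditioned on $M$ being invertible, the two experiments are exactly those that define the advantage. Hence $|\theta_i|\ge\varepsilon-4/q\ge3\varepsilon/4$.

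If $W_i$ is singular, then so is $M$, and the key is hidden, as observed in [CMS]. Indeed, except with probability at most $1/q$, the form $r$ is nonzero on $\ker M$. In that case $rb$ is uniform given $(M,r,Mb)$. Hence $|\theta_i|\le1/q\le\varepsilon/16$.

By Hoeffding's inequality, $O(\varepsilon^{-2}\log n)$ independent rounds estimate every $\theta_i$ to within $\varepsilon/5$ with high probability. Comparing the absolute values of the estimates with $\varepsilon/2$ tests the whole batch.

*Step 4: computing ranks.* Let $W$ have rank $\rho$, and let $R,S$ be uniform square matrices. If $c>\rho$, the leading $c\times c$ block of $RWS$ is singular.

If $c\le\rho$, that block is invertible with probability at least $1/16$. To see this, note that the first $c$ rows of $RW$ are uniform in the row space of $W$. They are linearly independent with probability greater than $1/4$. Given such rows, the block is uniform.

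So $O(\log n)$ trials of Step 2 or Step 3 decide whether $\rho\ge c$, where each block is padded to size $n$ with an identity matrix. In each trial we share $R,S$ across the batch, while each matrix uses its own threshold $c$. Parallel binary searches find all the ranks with $O(\log^2n)$ batch tests. This proves (b).

*Step 5: solving arbitrary systems.* For (a), first find the ranks using Steps 2 and 4. Consider a system $Wx=y$ of rank $\rho\ge1$; rank zero is trivial. Another $O(\log n)$ shared trials find $R,S$ for which the leading $\rho\times\rho$ block $W'$ of $RWS$ is invertible.

Let $R_\rho$ consist of the first $\rho$ rows of $R$. Solve $W'x'=R_\rho y$ by Step 1, with padding, and put $x=S\binom{x'}0$. Then $R_\rho(Wx-y)=0$. Since $R_\rho W$ has rank $\rho$, the map $R_\rho$ is injective on the column space of $W$. So $Wx=y$ whenever the system is consistent. A direct check decides which case holds. This proves (a). ∎

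**Corollary 11 (cryptography from worst-case hardness).** Fix a prime $p$ and constants $\gamma>0$ and $\eta>\frac1{4+4\gamma}$. Put $t=\lceil n^\gamma\rceil$ and $q=p^{\lceil\log^2n\rceil}$. Suppose that, for all large $n$, each randomized algorithm running in time $tn^{2+\eta}$ fails with probability greater than $1/3$ to compute the ranks of *some* list of $t$ matrices of size $n\times n$ over $\mathbb F_p$.

Then the key agreement over $\mathbb F_q$ runs in time $\widetilde O(n^2)$ and has the following security. For every $c<2+\eta$ there is $\zeta>0$ such that every time-$n^c$ adversary has advantage at most $n^{-\zeta}$ for all large $n$.

Under the same hypothesis for solving $t$ linear systems, $f$ is one-way with the same parameters.

*Proof.* Choose $\beta<2+\eta$ as in Theorem 3, and choose $\zeta>0$ with $\max(c,\beta)+2\zeta<2+\eta$. Rank is unchanged by field extension. So an advantage greater than $n^{-\zeta}$ at infinitely many $n$ would contradict the hypothesis, by Theorem 3(b).

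An inverter with success probability $n^{-\zeta}$ solves random invertible systems with probability at least $n^{-\zeta}-2/q$. Apply Theorem 3(a). A solution over $\mathbb F_q$ of a system over $\mathbb F_p$ gives a solution over $\mathbb F_p$, by applying an $\mathbb F_p$-linear projection onto $\mathbb F_p$ to each coordinate. ∎
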